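\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{rmk}[theorem]{Remark}

\newcommand{\D}{\mathbb{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Top}{\mathrm{Top}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}

\title{\Large\bf On the topological triviality of negatively curved bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Farrell and Ontaneda conjectured that a bundle with fiberwise negatively curved metrics over a simply connected base is topologically trivial. We prove this for orientable fibers whenever the dimension of the base is in the Igusa stable range. With no restriction on dimensions or orientability, we prove that such a bundle becomes topologically trivial after multiplication by a disc of twice the dimension of the fiber.
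\end{abstract}

\section{Introduction}

Let $M$ be a closed connected smooth manifold of dimension $n\geq 2$. We write $\Diff_0(M)$ and $\Top_0(M)$ for its groups of diffeomorphisms and homeomorphisms homotopic to the identity. Throughout, $B$ is a finite connected CW complex. A smooth $M$-bundle $E\to B$ is \emph{negatively curved} if its fibers carry metrics of negative sectional curvature which vary continuously in the $C^\infty$ topology. It is \emph{fiber homotopically trivial} if some map $E\to M$ restricts to a homotopy equivalence on every fiber, and \emph{topologically trivial} if some such map restricts to a homeomorphism on every fiber. A negatively curved bundle over a simply connected base is always fiber homotopically trivial \cite{FG16}.

Negatively curved bundles with a fiber homotopy trivialization are classified by the Teichm\"uller space $\cT^{<0}(M)$, the quotient of the space of negatively curved metrics on $M$ by scalings and by $\Diff_0(M)$. Forgetting the metrics gives a map
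\[
F:\cT^{<0}(M)\longrightarrow \cT(M)\simeq B\Diff_0(M),
\]
see \cite{FO09,FO10a}. This map can be essential. Farrell and Ontaneda \cite{FO09} found nonzero torsion classes in the image of $F_*$, and Bustamante, Farrell and Jiang \cite{BFJ17b} found classes of infinite order in some degree between $n+1$ and $2n$. These bundles are clutched by diffeomorphisms supported in a disc, so they are topologically trivial by the Alexander trick. Farrell and Ontaneda conjectured that \emph{every negatively curved bundle over a simply connected base is topologically trivial} (see \cite[\S1]{FG16}).

The evidence has been of three kinds. First, as noted in \cite{FG16}, the methods of Farrell and Ontaneda \cite{FO09,FO10a,FO10b} verify certain special cases in which $B$ is a sphere of dimension much smaller than $n$. Second, two associated bundles are known to be rigid. Farrell and Gogolev \cite{FG16} proved that the bundle of unit vectors tangent to the fibers is topologically trivial over $B$, and the vertical tangent bundle is topologically rigid by \cite{BFJ16}. Third, the image of $F_*$ consists of elements of finite order in the Igusa stable range \cite{BFJ17a}. Here we prove the conjecture in that range, for orientable fibers and for an arbitrary base.

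\begin{theorem}\label{main}
Let $E\to B$ be a fiber homotopically trivial negatively curved bundle whose fiber $M^n$ is orientable. If
\[
\dim B\leq \min\left\{\frac{n-7}{2},\frac{n-4}{3}\right\},
\]
then $E\to B$ is topologically trivial.
\end{theorem}

\begin{cor}\label{finite}
Let $M^n$ be a closed orientable negatively curved manifold and let $k\leq\min\{\frac{n-7}{2},\frac{n-4}{3}\}$ be a positive integer. If $\dim B\leq k$, then up to isomorphism only finitely many fiber homotopically trivial smooth $M$-bundles over $B$ admit fiberwise negatively curved metrics. Moreover, the image of $F_*:\pi_i\cT^{<0}(M)\to\pi_i\cT(M)$ is finite for $1\leq i\leq k$.
\end{cor}

\begin{rmk}
Negative curvature of the abstract fiber alone does not imply Theorem \ref{main} \cite{FO10b,FG16}, and Corollary \ref{finite} fails in higher degrees by \cite{BFJ17b}. We do not settle the conjecture itself outside the stable range or for nonorientable fibers. Theorem \ref{discs} below is what we can prove there.
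\end{rmk}

Theorem \ref{main} and its corollary are proved in Section \ref{se:stable}, by combining known results on pseudoisotopies with the next theorem. Write $T^vE$ for the vertical tangent bundle of $E\to B$. If $\xi$ is a Euclidean vector bundle over $E$, write $D(\xi)$ and $S(\xi)$ for its unit disc and sphere bundles. We regard these also as bundles over $B$.

\begin{theorem}\label{discs}
Let $E_0\to B$ and $E_1\to B$ be negatively curved bundles, and let $f:E_0\to E_1$ and $g:E_1\to E_0$ be mutually inverse fiber homotopy equivalences. Then there are isomorphisms
\begin{enumerate}
\item[(a)] $D(f^*T^vE_1)\cong D(g^*T^vE_0)$ of smooth bundles over $B$;
\item[(b)] $D(T^vE_0)\cong D(T^vE_1)$ of topological bundles over $B$;
\item[(c)] $B\times M\times\D^{2n}\cong E_1\times\D^{2n}$ of topological bundles over $B$, if $E_0=B\times M^n$ with a constant metric.
\end{enumerate}
Each of them covers $f$ up to homotopy over $B$.
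\end{theorem}

Thus, over every base, a fiber homotopically trivial negatively curved bundle becomes topologically trivial after multiplication by $\D^{2n}$. Restricting (b) to the boundary recovers the theorem of Farrell and Gogolev. Part (a) gives smooth information in all degrees. For example, the higher Franz--Reidemeister torsion of a bundle does not change on passing to a linear disc bundle \cite{Igu08}. It therefore vanishes for every fiber homotopically trivial negatively curved bundle with oriented fibers.

\begin{rmk}
The proof of (a) takes place in the quotient of a product of two universal covers by the diagonal action, a space used by Farrell and Hsiang \cite{FH81} and in \cite{BFJ16}. It also borrows the averaging along geodesics that Gromov \cite{Gro00} used to construct orbit equivalences, and that reappears in \cite{FG16}. The new observation is that one such average increases along the radial directions of both factors at once.
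\end{rmk}

Part (a) of Theorem \ref{discs} is proved in Section \ref{se:smooth}, and parts (b) and (c) in Section \ref{se:top}.

\section{Two disc bundle structures on one manifold}\label{se:smooth}

We will identify the total spaces of the vector bundles
\[
V_1=f^*T^vE_1\longrightarrow E_0\qquad\text{and}\qquad V_0=g^*T^vE_0\longrightarrow E_1,
\]
and then find a compact domain which is star-shaped in both. A map between bundles over $B$ is called \emph{smooth} if it is smooth on each fiber and its fiberwise derivatives of all orders are continuous. After a homotopy we may assume that $f$ and $g$ are smooth.

Fix $b\in B$ and let $X_0$ and $X_1$ be the universal covers of the two fibers over $b$. A lift $X_0\to X_1$ of $f$ identifies the two deck groups with a single group $\Gamma$, for which the lift is equivariant. Since $\Gamma$ has trivial center, $g$ has exactly one $\Gamma$-equivariant lift. We keep the letters $f$ and $g$ for these lifts. By the Cartan--Hadamard theorem, the maps
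\[
(x,v)\longmapsto (x,\exp_{f(x)}v)\qquad\text{and}\qquad (y,u)\longmapsto(\exp_{g(y)}u,y)
\]
identify the parts of $V_1$ and of $V_0$ lying over $b$ with $(X_0\times X_1)/\Gamma$. The resulting diffeomorphism between these parts is independent of the chosen lift of $f$, and the lifts can be chosen continuously near any $b$. Hence $V_0$ and $V_1$ have a common total space $Z$, which is a smooth bundle over $B$. We write its points as pairs $(x,y)$.

The two vector bundle projections are $\pr_0(x,y)=x\in E_0$ and $\pr_1(x,y)=y\in E_1$. Moving along geodesics gives homotopies over $B$
\begin{equation}\label{htpy}
\pr_1\simeq f\circ \pr_0,\qquad \pr_0\simeq g\circ \pr_1 .
\end{equation}
The norms of $V_0$ and $V_1$ are the functions
\[
\rho_0(x,y)=d(x,g(y)),\qquad \rho_1(x,y)=d(f(x),y).
\]
In particular their sublevel sets are compact. Let $R_i$ be the unit radial vector field of $V_i$, defined where $\rho_i>0$. Thus $R_0$ fixes $y$ and moves $x$ away from $g(y)$ along a geodesic, while $R_1$ fixes $x$ and moves $y$ away from $f(x)$.

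By compactness there is $\lambda\geq 1$, independent of $b$, such that $f$ and $g$ are $\lambda$-Lipschitz and such that $gf$ and $fg$ move points by at most $\lambda$. The triangle inequality gives
\begin{equation}\label{compare}
\rho_0\leq\lambda\rho_1+\lambda,\qquad \rho_1\leq\lambda\rho_0+\lambda,
\end{equation}
and also
\begin{equation}\label{qi}
d(f(x),f(x'))\geq \lambda^{-1}d(x,x')-2 .
\end{equation}
The curvatures of all the fibers are bounded above by one negative constant. So the Morse lemma \cite[III.H.1.7]{BH99} provides a constant $C$, independent of $b$, with the following property.
\begin{enumerate}
\item[(M)] The image under $f$ of a geodesic segment in $X_0$ is within Hausdorff distance $C$ of the geodesic segment joining its endpoints. The image of a geodesic ray is within Hausdorff distance $C$ of a geodesic ray with the same initial point.
\end{enumerate}

\begin{lemma}\label{function}
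There are a number $c_0$ and a smooth function $\Phi$ on $U=\{\rho_1\geq c_0\}\subset Z$ with the following properties. The functions $\rho_0$ and $\rho_1$ exceed $1$ on $U$, the difference $\Phi-\rho_1$ is bounded, and
\[
R_0\Phi>0,\qquad R_1\Phi>0 .
\]
\end{lemma}

\begin{proof}
Put $L=\lambda(2C+2\lambda+3)$, and consider points $(x,y)$ with $\rho_0>L$ and $\rho_1>\lambda L$. For $0\leq s\leq L$, let $x_s$ be the point at distance $s$ from $x$ on the geodesic from $x$ to $g(y)$. Define
\[
\Phi(x,y)=\frac1L\int_0^L d(f(x_s),y)\,ds .
\]
This is independent of the choice of lifts. Since $d(f(x_s),f(x))\leq\lambda L<\rho_1$, the integrand is positive. Hence $\Phi$ is smooth, and $|\Phi-\rho_1|\leq\lambda L$.

\smallskip
\emph{The derivative along $R_0$.} The flow of $R_0$ fixes $y$ and translates the parameter $s$. Therefore
\begin{equation}\label{r0}
R_0\Phi=\frac1L\Big(d(f(x),y)-d(f(x_L),y)\Big).
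\end{equation}
The point $x_L$ lies on the geodesic segment from $g(y)$ to $x$. By (M), the point $f(x_L)$ is within $C$ of the segment from $fg(y)$ to $f(x)$. With \eqref{qi} this gives
\begin{align*}
d(f(x),fg(y))&\geq d(f(x),f(x_L))+d(f(x_L),fg(y))-2C\\
&\geq \lambda^{-1}L-2-2C+d(f(x_L),fg(y)).
\end{align*}
Replacing $fg(y)$ by $y$ on both sides costs at most $2\lambda$. By the choice of $L$, the difference in \eqref{r0} is at least $1$. So $R_0\Phi\geq 1/L$.

\smallskip
\emph{The derivative along $R_1$.} Let $(x,y(t))$ be the integral curve of $R_1$ with $y(0)=y$. Let $u(t)$ be the unit vector at $x$ pointing to $g(y(t))$, so that $x_s(t)=\exp_x(s\,u(t))$. Consider
\[
J(s)=\frac{\partial}{\partial t}\Big|_{t=0}\exp_x(s\,u(t)),\qquad 0\leq s\leq\rho_0 .
\]
This is a normal Jacobi field along the geodesic from $x$ to $g(y)$, and $J(0)=0$. Its value $J(\rho_0)$ is the normal component of $dg(\dot y(0))$, so $|J(\rho_0)|\leq\lambda$. In nonpositive curvature the length of a Jacobi field is a convex function. Hence
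\[
|J(s)|\leq \lambda L/\rho_0\qquad\text{for }0\leq s\leq L .
\]
Let $\theta_s$ be the angle at $y$ between the geodesics to $f(x)$ and to $f(x_s)$. In the triangle with these three vertices, one side at $y$ has length $\rho_1$ and the side opposite $y$ has length at most $\lambda L<\rho_1$. Comparison with a Euclidean triangle gives $\theta_s\leq\arcsin(\lambda L/\rho_1)$. The first variation formula now yields
\[
\frac{d}{dt}\Big|_{t=0}d\big(f(x_s(t)),y(t)\big)\geq\cos\theta_s-\lambda|J(s)|
\geq\sqrt{1-\Big(\frac{\lambda L}{\rho_1}\Big)^2}-\frac{\lambda^2L}{\rho_0}.
\]
Averaging over $s$, we get the same lower bound for $R_1\Phi$. By \eqref{compare}, $\rho_0$ tends to infinity with $\rho_1$, so the bound tends to $1$. Any sufficiently large $c_0$ has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{discs}(a)]
Choose $c>c_0+\sup|\Phi-\rho_1|$ and put
\[
W=\{\rho_1\leq c_0\}\cup\{z\in U:\Phi(z)\leq c\}.
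\]
This set is compact. Since $\Phi<c$ where $\rho_1=c_0$, its frontier is the level set $\Sigma=\{\Phi=c\}$, which lies in the interior of $U$. The interior of $W$ contains the unit disc bundles of both $V_0$ and $V_1$.

Fix $i\in\{0,1\}$ and a unit vector $v\in S(V_i)$. The ray $t\mapsto tv$, $t>0$, is an integral curve of $R_i$. It begins inside $W$ and eventually leaves $W$. By Lemma \ref{function}, it can meet $\Sigma$ only transversally and in the outward direction. It therefore meets $\Sigma$ exactly once, at a time $t_i(v)>1$, and $t_i$ is smooth by the implicit function theorem. Thus
\[
W=\{tv: v\in S(V_i),\ 0\leq t\leq t_i(v)\}.
\]
Choose diffeomorphisms $\chi_a:[0,1]\to[0,a]$ which depend smoothly on $a\geq1$ and are the identity on $[0,\frac12]$. Then $tv\mapsto\chi_{t_i(v)}(t)\,v$ is a smooth isomorphism $D(V_i)\to W$ which commutes with the projection of $V_i$. Using both values of $i$, we obtain
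\begin{equation}\label{both}
D(V_1)\cong W\cong D(V_0)
\end{equation}
as smooth bundles over $B$. By \eqref{htpy}, the composite covers $f$ up to homotopy.
\end{proof}

\section{Topological isomorphisms of disc bundles}\label{se:top}

To deduce parts (b) and (c) of Theorem \ref{discs}, we compare $V_1$ with $T^vE_0$ through the sphere at infinity. The following lemma is standard (compare \cite{FG16,BFJ17a}).

\begin{lemma}\label{infinity}
There is a homeomorphism $D(T^vE_0)\to D(V_1)$ over $E_0$. Likewise there is a homeomorphism $D(T^vE_1)\to D(V_0)$ over $E_1$.
\end{lemma}

\begin{proof}
Let $v$ be a unit vector at $x\in X_0$ and let $\gamma_v$ be the geodesic ray that it determines. By (M), the path $f\circ\gamma_v$ is within Hausdorff distance $C$ of a ray starting at $f(x)$. This ray is unique, because distinct rays from one point diverge. Let $\phi(v)$ be its initial vector. We obtain a map $\phi:S(T^vE_0)\to S(V_1)$ over $E_0$. It is bijective, since $f$ and $g$ induce inverse bijections between the spheres at infinity.

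Suppose that $v_m\to v$, where the base points and the points of $B$ may vary with $m$. In a local trivialization, the paths $f\circ\gamma_{v_m}$ converge locally uniformly to $f\circ\gamma_v$. So if $w$ is a limit point of the sequence $\phi(v_m)$, then $f\circ\gamma_v$ stays within $C$ of $\gamma_w$. This forces $w=\phi(v)$. Thus $\phi$ is continuous, and by compactness it is a homeomorphism. Extend it radially to the disc bundles. The second statement follows by symmetry.
\end{proof}

\begin{proof}[Proof of Theorem \ref{discs}(b) and (c)]
Part (b) follows from Lemma \ref{infinity} and \eqref{both}.

For (c), immerse $M$ in $\R^{2n}$ and let $\nu$ be the normal bundle, regarded as a bundle over $E_0=B\times M$. Then $T^vE_0\oplus\nu$ is trivial of rank $2n$. By \eqref{htpy}, the Euclidean vector bundles $\pr_0^*\nu$ and $\pr_1^*g^*\nu$ over $W$ are isomorphic. We compute their disc bundles using the two descriptions of $W$ in \eqref{both}. The first is
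\[
D(V_1)\times_{E_0}D(\nu)\cong D(T^vE_0)\times_{E_0}D(\nu)\cong B\times M\times\D^{2n},
\]
where we used Lemma \ref{infinity}. The second is
\[
D(V_0)\times_{E_1}D(g^*\nu)\cong D\big(g^*(T^vE_0\oplus\nu)\big)\cong E_1\times\D^{2n}.
\]
The homeomorphisms in the first display are over $E_0$, and those in the second are over $E_1$. So the resulting isomorphism is over $B$, and it covers $f$ up to homotopy by \eqref{htpy}.
\end{proof}

\begin{rmk}
Strict negativity of the curvature was used only to obtain (M) and the triviality of the center of $\Gamma$. Theorem \ref{discs} therefore also holds for nonpositively curved fibers whose fundamental group is word hyperbolic.
\end{rmk}

\section{Cancelling the disc in the Igusa stable range}\label{se:stable}

In this section $M^n$ is a closed orientable negatively curved manifold, and $k$ is an integer with $1\leq k\leq\min\{\frac{n-7}{2},\frac{n-4}{3}\}$. We show that over a base of dimension at most $k$, multiplying an $M$-bundle by a disc cannot make it trivial. We first collect the results on pseudoisotopies that we need.

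Let $I=[0,1]$. For a compact manifold $V$, let $P(V)$ be the group of homeomorphisms of $V\times I$ which are the identity on $V\times 0\cup\partial V\times I$. Let $\cP(V)$ be the limit of the spaces $P(V\times I^m)$ under stabilization. For $h\in P(V)$, let $e(h)$ be the homeomorphism of $V$ obtained by restricting $h$ to $V\times1$. With $r$ the reflection of $I$, the standard involution of $P(V)$ is
\begin{equation}\label{inv}
\bar h=(e(h)\times\id_I)^{-1}\circ(\id_V\times r)\circ h\circ(\id_V\times r).
\end{equation}
On homotopy groups it anticommutes with stabilization \cite{Hat78}. So $\pi_*\cP(V)$ has an involution $z\mapsto\bar z$ compatible with the one on $\pi_*P(V)$, and this involution is natural for codimension zero embeddings. Let $Q$ be the Hilbert cube.

\begin{enumerate}
\item[(P1)] \emph{Stability} (Igusa \cite{Igu88}; see \cite[\S1.4]{WJR13} for the topological case). The map $P(M\times I^m)\to P(M\times I^{m+1})$ is $k$-connected for every $m\geq0$.

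\item[(P2)] \emph{Hilbert cube manifolds} (Chapman \cite{Cha76}; see also \cite{Hat78}). Multiplication by $Q$ identifies $\cP(M)$ with the homotopy fiber of the map from $\Top(M\times I\times Q)$ to the space of self homotopy equivalences of $M$. The components of the latter space are contractible, because $M$ is aspherical and $\pi_1M$ has trivial center. Hence
\[
B\cP(M)\simeq B\Top_0(M\times I\times Q).
\]
Under this equivalence, the stabilization $P(M)\to\cP(M)$ becomes $j(h)=h\times\id_Q$.

\item[(P3)] \emph{Hatcher's spectral sequence} \cite[\S2]{Hat78}. There is a spectral sequence with $E^1_{pq}=\pi_qP(M\times I^p)$ converging to $\pi_{p+q+1}(\widetilde{\Top}(M)/\Top(M))$, where $\widetilde{\Top}(M)$ is the group of block homeomorphisms. For $q\leq k-1$ one has
\[
E^2_{pq}=H_p(\Z/2;\pi_q\cP(M)),
\]
with $\Z/2$ acting by the involution up to sign. By the topological rigidity theorem of Farrell and Jones \cite{FJ93}, $\widetilde{\Top}(M)$ is equivalent to the space of self homotopy equivalences of $M$. So the abutment is $\pi_{p+q}\Top_0(M)$, and the edge homomorphism is $e_*:\pi_qP(M)\to\pi_q\Top_0(M)$.

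\item[(P4)] \emph{Reduction to circles} (Farrell and Jones \cite{FJ87}; see also \cite{ELPUW18}). For each conjugacy class of maximal cyclic subgroups of $\pi_1M$, choose an embedded circle in $M$ which carries it, and let $V_\alpha$ be a tubular neighborhood of this circle. The sum of the inclusions is a weak equivalence from the weak product of the spaces $B\cP(V_\alpha)$ to $B\cP(M)$.

\item[(P5)] \emph{The Nil terms.} The space $B\cP(S^1\times\D^{n-1})$ is weakly equivalent to a product of two spaces whose homotopy groups are interchanged by the involution. In more detail, it is the loop space of the topological Whitehead space of $S^1$ \cite{WJR13}, which is the product of the two Nil terms of $A(S^1)$ \cite{HKVWW01}. The canonical involution of $A(S^1)$ transposes these terms \cite{HKVWW02}. Since $S^1\times\D^{n-1}$ is parallelizable, the canonical involution agrees up to sign with the geometric one \cite{Vog85}.
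\end{enumerate}

Since $M$ is orientable, each $V_\alpha$ is diffeomorphic to $S^1\times\D^{n-1}$. This is the only use of orientability. Combining (P2), (P4) and (P5), we obtain a weak equivalence
\[
B\Top_0(M\times I\times Q)\simeq\cN_+\times\cN_- .
\]
The corresponding splitting $\pi_q\cP(M)=N_q^+\oplus N_q^-$ has its two summands interchanged by the involution. Let $p_+$ be the projection to $\cN_+$, and define
\[
\sigma:\Top_0(M)\longrightarrow\Top_0(M\times I\times Q),\qquad\sigma(\varphi)=\varphi\times\id .
\]

\begin{lemma}\label{cancel}
The map $p_+\circ B\sigma:B\Top_0(M)\to\cN_+$ is $(k+1)$-connected.
\end{lemma}

\begin{proof}
We must show that $(p_+)_*\sigma_*:\pi_q\Top_0(M)\to N_q^+$ is surjective for $q\leq k$ and injective for $q\leq k-1$.

The homeomorphism group of $I\times Q\cong Q$ is path connected \cite{Won67}, so $r\times\id_Q$ is isotopic to the identity. Conjugation by it therefore acts trivially on the homotopy groups of $\Top_0(M\times I\times Q)$. Multiplying \eqref{inv} by $Q$, and also restricting \eqref{inv} to $M\times1$, we find that every $x\in\pi_qP(M)$ satisfies
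\begin{equation}\label{norm}
\sigma_*e_*x=j_*x-\overline{j_*x},\qquad e_*\bar x=-e_*x .
\end{equation}

Let $q\leq k$ and $z\in N_q^+$. By (P1) there is $x\in\pi_qP(M)$ with $j_*x=z$. Since $\bar z\in N_q^-$, the first formula in \eqref{norm} gives
\begin{equation}\label{left}
(p_+)_*\sigma_*e_*x=z .
\end{equation}
This proves surjectivity.

Now let $q\leq k-1$, and use (P1) to identify $\pi_qP(M)$ with $N_q^+\oplus N_q^-$. Every homotopy group of $\cP(M)$ is a $\Z/2$-module induced from the trivial subgroup, so its homology vanishes in positive degrees. By (P3), the only term of total degree $q$ on the $E^2$ page which can be nonzero is $E^2_{0q}$. Hence $e_*$ maps onto $\pi_q\Top_0(M)$. By the second formula in \eqref{norm}, the subgroups $N_q^+$ and $N_q^-$ have the same image under $e_*$. So the restriction $e_*:N_q^+\to\pi_q\Top_0(M)$ is already onto. By \eqref{left}, the map $(p_+)_*\sigma_*$ is a left inverse of this restriction. It is therefore injective.
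\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $k=\dim B\geq1$. Identify $M$ with one fiber of $E$, together with its metric. Compose the fiber homotopy trivialization with a self homotopy equivalence of $M$ so that it is homotopic to the identity on this fiber. By Dold's theorem it defines a fiber homotopy equivalence $g:E\to B\times M$. It also reduces the structure group of $E$ to $\Diff_0(M)$. Let $\kappa:B\to B\Top_0(M)$ classify the underlying topological bundle.

By Theorem \ref{discs}(c), the bundle $E\times\D^{2n}$ has a topological trivialization which covers $g$ up to homotopy. Multiply by $Q$ and use a homeomorphism $\D^{2n}\times Q\cong I\times Q$. This trivializes $E\times I\times Q$ as a bundle with structure group $\Top_0(M\times I\times Q)$. So $B\sigma\circ\kappa$ is null-homotopic, and hence so is $p_+\circ B\sigma\circ\kappa$.

A $(k+1)$-connected map is injective on homotopy classes of maps from a $k$-dimensional complex. By Lemma \ref{cancel}, the map $\kappa$ is null-homotopic. Hence $E$ is topologically trivial.
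\end{proof}

\begin{proof}[Proof of Corollary \ref{finite}]
We combine Theorem \ref{main} with the smoothing argument of \cite{BFJ17a}. Let $\Top(n)$ be the group of homeomorphisms of $\R^n$. Let $E\to B$ be a fiber homotopically trivial negatively curved $M$-bundle, and let $h:E\to B\times M$ be a topological trivialization.

By smoothing theory \cite{BL74}, \cite[Essay V]{KS77}, the smooth bundle $E$ is determined by the homotopy class of a section $s_E$ of a fixed bundle over $B\times M$ with fiber $\Top(n)/O(n)$. This section records the linear structure that $T^vE$ puts on the topological tangent bundle. Let $X$ be the universal cover of $M$. Then the value of $s_E$ at $h(z)$ is represented by the homeomorphism $\tilde h\circ\exp_z:T^v_zE\to X$, where $\tilde h$ is the lift of $h$.

On each fiber $\tilde h$ is a quasi-isometry, so it extends to a homeomorphism of the compactifications by the spheres at infinity. The extension varies continuously, as in Lemma \ref{infinity}. Hence $s_E$ lifts to a section of a second fixed bundle, whose fiber is
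\[
\Top(\D^n)/O(n)\simeq\Top(n-1)/O(n-1).
\]

Let $m$ be the even one of the numbers $n-1$ and $n$. Then $m\geq8$, and $\pi_i(\Top(m)/O(m))$ is finite for $i\leq 2m-2$. For $i\leq m$ this group is the finite group $\pi_i(\Top/O)$ \cite[Essay V]{KS77}. For $i>m$ it is $\pi_{i-m}B\Diff(\D^m,\partial)$ by Morlet's theorem \cite{BL74}. The latter group is finitely generated \cite{Kup19} and is rationally trivial for $i-m<m-1$ \cite{KRW25}.

Since $\dim(B\times M)\leq n+k\leq2m-2$, obstruction theory shows that one of the two fixed bundles has only finitely many homotopy classes of sections. So there are only finitely many possibilities for $E$.

For the last assertion take $B=S^i$, and normalize $h$ to be the identity over the base point. The same argument shows that the class of $E$ in $\pi_iB\Diff_0(M)$ lies in the image of the $i$-th homotopy group of one of the two spaces of sections. That group is finite, because $n+i\leq 2m-2$.
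\end{proof}

\end{document}
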